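\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Almost reducibility up to the boundary]{Almost reducibility up to the boundary of the subcritical strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a subcritical analytic one-frequency $SL(2,\R)$ cocycle is almost reducible on its whole closed subcritical strip, provided that it is holomorphic near this strip, and we find the sharp regularity of the convergence at the boundary. For every irrational frequency $\alpha$, convergence in $C^s$ is possible if $s<2\tau(\alpha)$ and impossible if $s>2\tau(\alpha)$, where $\tau(\alpha)=\limsup \ln q_{n+1}/\ln q_n$. The same transition occurs for critical cocycles homotopic to a constant, whose strip is the real circle. In particular, convergence with all derivatives is possible exactly when $\alpha$ is Liouville.
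\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$. An irrational frequency $\alpha$, a phase $x\in\T$ and a real analytic potential $V$ on $\T$ determine the Schr\"odinger operator
\[
(H_{V,\alpha,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\qquad n\in\Z.
\]
Its solutions at the energy $E\in\R$ are propagated by the cocycle $(\alpha,A_E)$, where
\[
A_E(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}.
\]
For any analytic cocycle $(\alpha,A)$, put $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$ and
\[
L_y(A)=\lim_{n\to\infty}\frac1n\int_\T\ln\|A_n(x+iy)\|\,dx .
\]
In Avila's global theory \cite{Aglobal}, an $SL(2,\R)$ cocycle with $L_0(A)=0$ is \emph{subcritical} if $L_y(A)=0$ for all small $y$, and \emph{critical} otherwise. The almost reducibility conjecture (ARC), which goes back to Avila and Jitomirskaya \cite{AJ}, says that a subcritical cocycle has analytic conjugates that converge to a constant on some fixed strip.

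Results near constants were obtained in \cite{E,AJ,HY}. Avila proved the ARC in \cite{A3} for $\beta(\alpha)>0$ and in \cite{A2} for $\beta(\alpha)=0$. Here $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$, and the $q_n$ are the continued fraction denominators of $\alpha$. Ge \cite{Ge} gave a proof by duality for trigonometric polynomial potentials and $\beta(\alpha)=0$; see also Han and Schlag \cite{HS}. Ge's theorem gives convergence on $\{|\Im z|<r\}$ for every $r$ strictly smaller than the subcritical radius
\[
h(E)=\sup\{y\ge0: L_y(A_E)=0\}.
\]
More recently, the preprint \cite{IM} has characterized almost reducibility by almost conformal Hermitian metrics and solved the ARC for matrices of any size.

Almost reducibility is impossible on a strip wider than the subcritical one. This paper deals with the boundary, where the acceleration jumps, and where to our knowledge the earlier results do not apply. We show that almost reducibility persists there, and we determine how many derivatives can be made to converge. The answer depends only on
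\[
\tau(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{\ln q_n}\in[1,\infty].
\]
This exponent is $1$ for almost every $\alpha$, and it is infinite exactly for Liouville $\alpha$.

\begin{Definition}
For $h\ge0$, let $\mathcal G_h$ be the group of analytic maps $\T\to SL(2,\R)$ that extend holomorphically to some neighborhood of $\{|\Im z|\le h\}$. For real $s\ge0$, put
\[
\|F\|_{h,s}=\sup_{|y|\le h}\|F(\cdot+iy)\|_{C^s(\T)},
\]
where $C^s$ is the H\"older space when $s$ is not an integer.
\end{Definition}

\begin{Theorem}\label{main}
Let $\alpha\in\R\backslash\Q$ and $h\ge0$. Let $A\in\mathcal G_h$ be homotopic to a constant, with $L_h(A)=0$.
\begin{enumerate}
\item For every $0\le s<2\tau(\alpha)$ there are $B_n\in\mathcal G_h$ such that
\[
\|B_n(\cdot+\alpha)^{-1}A(\cdot)B_n(\cdot)-I\|_{h,s}\to0 .
\]
\item Suppose that $L_y(A)>0$ for $y>h$, and let $s>2\tau(\alpha)$. Then there is no sequence $B_n\in C^s(\T,GL(2,\C))$ such that $B_n(\cdot+\alpha)^{-1}A(\cdot+ih)B_n(\cdot)$ converges in $C^s(\T)$ to a constant invertible matrix.
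\end{enumerate}
\end{Theorem}

If $V$ is a nonconstant trigonometric polynomial, then $A_E$ is entire and $L_y(A_E)\to\infty$ as $y\to\infty$. So both parts apply with $h=h(E)$ whenever $L_0(A_E)=0$.

\begin{Corollary}\label{cor}
Let $V$ be a nonconstant trigonometric polynomial, $\alpha\in\R\backslash\Q$ and $L_0(A_E)=0$. Then $(\alpha,A_E)$ is almost reducible on the closed strip $\{|\Im z|\le h(E)\}$. Convergence in $\|\cdot\|_{h(E),s}$ can be achieved for all $s<2\tau(\alpha)$, in particular for all $s<2$, and for no $s>2\tau(\alpha)$. Convergence with all derivatives can be achieved if and only if $\alpha$ is Liouville.
\end{Corollary}

\begin{Remark}
Already for $s=0$, Corollary \ref{cor} extends \cite[Theorem 1.1]{Ge} to the optimal width $r=h(E)$ and to all irrational $\alpha$. It also allows $h(E)=0$. For instance, the critical almost Mathieu cocycle at any energy in the spectrum is $C^s$ almost reducible for all $s<2\tau(\alpha)$, although it is not analytically almost reducible.
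\end{Remark}

\begin{Remark}
Part (2) also excludes $PSL(2,\R)$-valued conjugacies, since an antiperiodic lift can be multiplied by $e^{\pi ix}$. We do not decide the single borderline value $s=2\tau(\alpha)$. Nor do we treat cocycles that fail to extend holomorphically across the boundary of their subcritical strip.
\end{Remark}

The proof of (1) has three stages. In Section \ref{sec:apriori}, for $h>0$, we conjugate $A$ to within about $\delta$ of a rotation on the strip of width $h+\delta$. This already gives $s<1$. The tool is the Wiener--Masani factorization of a Lyapunov metric, and we claim no novelty for the use of almost invariant metrics; see \cite{IM} and, in the continuous category, \cite{ABD}.

The main stage occupies Sections \ref{sec:glue} and \ref{sec:lower}. We write the effect of the remaining error as a product of triangular matrices, and then make each factor very small by an oscillating diagonal conjugacy. The price is a term of size about $1/q_{n+1}$ and frequency about $q_n$, which gives $s<\tau(\alpha)$. The local frames used here are analogues of Fatou coordinates. The large effect that a tiny perturbation can have after a hyperbolic stretch is familiar from constructions such as \cite{WY}.

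In Section \ref{sec:parabolic}, a parabolic normal form squares the size of the error, which doubles the exponent. Section \ref{sec:ar} combines the three stages. Part (2) is proved in Section \ref{sec:sharp}.

\section{Preliminaries}

The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{Continued fraction expansion}
Let $p_n/q_n$ be the convergents of $\alpha$, and put $T_n=|q_n\alpha-p_n|^{-1}$. Then $q_{n+1}\le T_n\le2q_{n+1}$, and $\{k\alpha\}_{0\le k<q_n}$ is $2/q_n$-dense in $\T$. If $\tau_1>\tau(\alpha)$, then $\|k\alpha\|_{\R/\Z}\ge c|k|^{-\tau_1}$ for all $k\ne0$. We also use the Denjoy--Koksma inequality
\[
\Big|\sum_{j=0}^{q_n-1}\phi(x+j\alpha)-q_n\int_\T\phi\Big|\le\int_\T|\phi'|,\qquad \phi\in C^1(\T,\R).
\]

\subsection{Cocycles and Lyapunov exponents}
We put $A_0=I$ and $A_{-n}(z)=A_n(z-n\alpha)^{-1}$, and we write
\[
A^B=B(\cdot+\alpha)^{-1}AB,\qquad\text{so that}\qquad (A^B)^{B'}=A^{BB'}.
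\]
We use the matrices
\[
R_\theta=\begin{pmatrix}\cos2\pi\theta&-\sin2\pi\theta\\ \sin2\pi\theta&\cos2\pi\theta\end{pmatrix},\quad
\Delta(g)=\begin{pmatrix}e^g&0\\0&e^{-g}\end{pmatrix},\quad
U_+(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad
U_-(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix}.
\]
On $SL(2,\C)$, inversion is the restriction of a linear isometry, namely the adjugate.

For an analytic $SL(2,\R)$ cocycle, $y\mapsto L_y(A)$ is nonnegative, even and convex. By Avila's quantization theorem \cite{Aglobal}, its right derivative takes values in $2\pi\Z$, so it is piecewise affine. By Furman's theorem \cite{F}, for each $y$ and each $\ell>L_y(A)$ we have $\|A_n(x+iy)\|\le Ce^{\ell|n|}$, uniformly in $x\in\T$ and $n\in\Z$.

\subsection{Analytic functions and trigonometric polynomials}
Let $\T_r=\{z\in\C/\Z:|\Im z|<r\}$, and let $\|\cdot\|_r$ be the supremum norm on $\T_r$ (on $\T$ if $r=0$). A function is \emph{real} if $F(\bar z)=\overline{F(z)}$, and $C^\omega_r$ denotes the group of bounded real holomorphic maps $\T_r\to SL(2,\C)$. Cauchy's estimates give
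\begin{equation}\label{cauchy}
\|F\|_{h,s}\le C_s\delta^{-s}\|F\|_{h+\delta},\qquad 0<\delta\le1.
\end{equation}
A trigonometric polynomial $F$ of degree at most $K$ satisfies
\begin{equation}\label{bern}
\|F\|_{r+\delta}\le e^{2\pi K\delta}\|F\|_r .
\end{equation}
Let $\mathcal V_K$ be the de la Vall\'ee Poussin mean in the variable $x=\Re z$. It is the convolution with a real trigonometric polynomial of degree at most $2K$ and $L^1$ norm at most $3$, and it fixes the modes $|k|\le K$. By Jackson's theorem, $\|F-\mathcal V_KF\|_0\le C_sK^{-s}\|F\|_{C^s}$.

\subsection{Matrix factorization}
We need the following classical result.

\begin{Theorem}[\cite{WM,HL}]\label{WM}
Let $H$ be a measurable Hermitian matrix function on the unit circle with $I\le H\le CI$. There is a holomorphic matrix function $W$ on the disc such that $W$ and $W^{-1}$ are bounded and $W^*W=H$ almost everywhere on the circle. It is unique up to left multiplication by a constant unitary matrix.
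\end{Theorem}

By conformal mapping, the same holds on any strip $\{z\in\C:|\Im z|<r\}$.

\section{An a priori bound beyond the subcritical strip}\label{sec:apriori}

\begin{Lemma}\label{metric}
Let $r>0$, $A\in\mathcal G_r$ and $\ell>L_r(A)$. There are $t\in[0,1)$ and a bounded real holomorphic map $B:\{z\in\C:|\Im z|<r\}\to SL(2,\C)$ such that $B(z+1)=B(z)R_t$ and $\|A^B(z)\|\le e^\ell$ throughout the strip.
\end{Lemma}

\begin{proof}
On the lines $\Im z=\pm r$, put
\[
H(z)=\sum_{n\in\Z}e^{-2\ell|n|}A_n(z)^*A_n(z).
\]
The series converges uniformly, $I\le H\le CI$, and a shift of the index gives
\begin{equation}\label{lyap}
e^{-2\ell}H(z)\le A(z)^*H(z+\alpha)A(z)\le e^{2\ell}H(z).
\end{equation}
Let $W$ be the unique factor in Theorem \ref{WM} with $W(0)$ positive definite. Since $H(\bar z)=\overline{H(z)}$, the map $\overline{W(\bar z)}$ is another such factor, so $W$ is real. Since $H$ is periodic, $W(z+1)=UW(z)$ for a constant unitary $U$. This $U$ is real and $\det W>0$ on $\R$, so $U$ is a rotation.

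Take $B=(\det W)^{1/2}W^{-1}$. By \eqref{lyap}, the singular values of $W(z+\alpha)A(z)W(z)^{-1}$ lie in $[e^{-\ell},e^\ell]$ almost everywhere on the boundary. The matrix $A^B$ is a scalar multiple of this one and has determinant one, so $\|A^B\|\le e^\ell$ there. The maximum principle for bounded holomorphic functions finishes the proof.
\end{proof}

\begin{Proposition}\label{apriori}
Let $A$ and $h$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $h>0$, then for every small $\delta>0$ there are $B\in C^\omega_{h+\delta}$ and $\theta\in[0,1)$ with
\[
\|A^B-R_\theta\|_{h+\delta}\le C\delta\ln(1/\delta).
\]
\item If $h=0$, then for every large $n$ there are $B\in\mathcal G_0$ and $\theta\in[0,1)$ with
\[
\|A^B-R_\theta\|_0\le C/q_n,\qquad \|A^B\|_{C^k}\le q_n^{C_k}\quad(k\ge1).
\]
\end{enumerate}
The constants do not depend on $\delta$ or $n$.
\end{Proposition}

\begin{proof}
Let $r=h+2\delta$. By convexity, $L_r(A)\le C\delta$. Lemma \ref{metric} gives a map $B_0$ such that $M=A^{B_0}$ satisfies $\|M\|\le1+C\delta$ on the strip. The function $M^{-1}-M^*$ is then harmonic and $O(\delta)$, and its $\partial_z$ derivative is $(M^{-1})'$. The gradient estimate for harmonic functions yields
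\begin{equation}\label{grad}
\|M'(z)\|\le \frac{C\delta}{r-|\Im z|}.
\end{equation}
The map $B_1(z)=B_0(z)R_{-tz}$ belongs to $C^\omega_r$, and $A^{B_1}(z)=R_{t(z+\alpha)}M(z)R_{-tz}$.

(1) Integrate \eqref{grad} along $[0,1]$ and then vertically. This gives $\|M(z)-M(0)\|\le C\delta\ln(1/\delta)$ for $0\le\Re z\le1$ and $|\Im z|\le h+\delta$. The real matrix $M(0)$ is within $C\delta$ of a rotation, and $R_{tz}$ is bounded and commutes with rotations. So $B=B_1$ works.

(2) Take $q=q_n$ and $\delta=1/q$. By \eqref{grad}, the derivative of $A^{B_1}$ is bounded by $C$ on $\T_\delta$. Let $2\pi\phi(x)$ be the argument of the first column of $A^{B_1}(x)$. The function $\phi$ is periodic, because $A^{B_1}$ is homotopic to a constant. On $\T$ we have $A^{B_1}=R_\phi+O(\delta)$ and $|\phi^{(k)}|\le C_kq^{k-1}$ for $k\ge1$. Put
\[
g(x)=-\frac1q\sum_{0\le l<j<q}\phi(x+l\alpha),\qquad\text{so that}\qquad
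\phi(x)+g(x)-g(x+\alpha)=\frac1q\sum_{j=0}^{q-1}\phi(x+j\alpha).
\]
By the Denjoy--Koksma inequality, the last expression is within $C/q$ of a constant. So $B=B_1R_g$ works.
\end{proof}

\section{A gluing trick}\label{sec:glue}

Let $\mathcal U\subset\C/\Z$ be either $\T$ or an annulus $\{0<\Im z<r\}$. Let $a\ge10$ and $b\ge1$ be integers, and let $\xi\equiv b\alpha\pmod 1$ satisfy $0<|\xi|\le1/(10a)$. The translation by $\alpha$ lifts to a covering of $\mathcal U$:
\[
\Omega=\{(z,w)\in\mathcal U\times\C: w\equiv bz \bmod 1\},\qquad S(z,w)=(z+\alpha,w+\xi).
\]
We write $t=\Re w$. Every orbit of $S$ meets $\{|t|\le1\}$.

For $j=1,\dots,7$, let $I_j=\{t:|at-j/2|\le1/6\}$. These are disjoint subintervals of $[1/(3a),1/2]$, and
\begin{equation}\label{sign}
(-1)^j\cos2\pi at\ge1/2\qquad\text{for }t\in I_j.
\end{equation}
Let $\chi_j:\R\to[0,1]$ be smooth, equal to $0$ to the left of the middle third of $I_j$ and to $1$ to its right, with $|\chi_j^{(k)}|\le C_ka^k$.

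\begin{Lemma}\label{glue}
Let $A:\mathcal U\to SL(2,\C)$, $X:\Omega\to SL(2,\C)$, $N_j:\Omega\to sl(2,\C)$ and $\psi:\mathcal U\to\C$ be analytic. Let $D\in SL(2,\C)$ be diagonal and $g_0\in\C$. Suppose that
\[
X\circ S=AXD^{-1},\qquad N_j\circ S=DN_jD^{-1},\qquad
X(z,w)^{-1}X(z,w-1)=e^{N_1}\cdots e^{N_7}\Delta(g_0).
\]
Then the formula
\[
Z=Xe^{\chi_1(t)N_1}\cdots e^{\chi_7(t)N_7}\Delta(wg_0+\psi),\qquad 0\le t<1,
\]
defines a smooth map $Z:\mathcal U\to SL(2,\C)$. Put
\[
\widetilde N_j=\Delta(wg_0+\psi)^{-1}N_j\Delta(wg_0+\psi),\qquad \phi=\psi-\psi(\cdot+\alpha)-\xi g_0 .
\]
For $t\in I_j$ we have
\begin{equation}\label{glued}
A^Z=D\Delta(\phi)\exp\big((\chi_j(t)-\chi_j(t+\xi))\widetilde N_j\big),\qquad
Z^{-1}\bar\partial Z=\tfrac b2\chi_j'(t)\widetilde N_j .
\end{equation}
For the other $t\in[0,1)$ we have $A^Z=D\Delta(\phi)$ and $\bar\partial Z=0$. The statements about $\bar\partial Z$ refer to the annulus.
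\end{Lemma}

\begin{proof}
For $|t-1|\le1/(3a)$ the expression for $Z$ equals $X(z,w-1)\Delta((w-1)g_0+\psi)$, which is its value at $(z,w-1)$. So $Z$ is smooth on $\mathcal U$, and the formula remains valid at $S(z,w)$ when $0\le t<1$.

Let $t\in I_j$. At both $t$ and $t+\xi$ we have $\chi_l=1$ for $l<j$ and $\chi_l=0$ for $l>j$. The map $Y=Xe^{N_1}\cdots e^{N_{j-1}}$ is analytic and satisfies $Y\circ S=AYD^{-1}$. Hence
\begin{align*}
Z(z)&=Ye^{\chi_j(t)N_j}\Delta(wg_0+\psi(z)),\\
Z(z+\alpha)&=AYe^{\chi_j(t+\xi)N_j}D^{-1}\Delta((w+\xi)g_0+\psi(z+\alpha)).
\end{align*}
Both identities in \eqref{glued} follow. If $t$ lies in no $I_j$, then each $\chi_l$ is locally constant at $t$ and has the same value at $t+\xi$, and the same computation applies.
\end{proof}

In our applications $N_j$ is strictly upper triangular for even $j$ and strictly lower triangular for $j=1,3,5$, and $\Re\psi$ is a positive multiple of $\cos2\pi at$. By \eqref{sign}, the conjugation by $\Delta(\psi)$ then contracts each of these $N_j$ on the interval where it is switched on.

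\section{Lowering the frequency of the error}\label{sec:lower}

Fix $0<\sigma\le1/10$. The \emph{parameters of scale $n$} are
\[
q=q_n,\qquad p=p_n,\qquad \eta=q\alpha-p,\qquad T=1/|\eta|,\qquad a=\lfloor T^\sigma\rfloor .
\]
Note that $q\le T$, and that $e^{-ca}$ is smaller than any fixed power of $1/T$ when $n$ is large.

\subsection{Strips of positive width}

\begin{Proposition}\label{lower}
Fix $h>0$. The following holds for large $n$, with constants depending only on $h$ and $\sigma$. Let $h\le r\le h+1$, $\theta\in\R$ and $A\in C^\omega_r$, and suppose that
\[
\|A-R_\theta\|_r\le T^{-12}.
\]
Put $r_+=r+1/(a^2q)$. Then there are $B\in C^\omega_r$ and $\Gamma\in C^\omega_{r_+}$ such that
\[
\|B\|_r\le Ce^a,\qquad \|A^B-\Gamma\|_r\le e^{-ca},\qquad \|\Gamma-R_\theta\|_{r_+}\le Ca^2/T .
\]
\end{Proposition}

\begin{proof}
Write $y=\Im z$ and $Q=aq$. We use Section \ref{sec:glue} with $\mathcal U=\{0<y<r\}$, $b=q$ and $\xi=\eta$. In Steps 1--3 we work in the orthonormal basis of $\C^2$ that diagonalizes all rotations, so that $R_\theta$ becomes $D=\Delta(2\pi i\theta)$.

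\smallskip\noindent\textbf{Step 1: a frame on the covering.} Define
\[
X(z,w)=T^{-2}\sum_{j\in\Z}e^{-\pi(w+j\eta)^2/T^2}A_j(z)^{-1}D^j .
\]
The series converges locally uniformly on $\Omega$. Since $A_j(z+\alpha)^{-1}=A(z)A_{j+1}(z)^{-1}$, we have $X\circ S=AXD^{-1}$.

Let $|t|\le3$. Since $|\Im w|\le Tr$, the scalar weights in the series are $O(T^{-2}e^{-j^2/T^4})$. By Poisson summation their sum is
\[
\sum_{l\in\Z}e^{-\pi T^4l^2}e^{2\pi ilw/\eta}=1+O(e^{-T^4}).
\]
Moreover $\|A_j^{-1}D^j-I\|\le e^{|j|T^{-12}}-1$. Therefore $X=I+O(T^{-10})$ for $|t|\le3$.

The function $\det X$ is $S$-invariant, so it is $1+O(T^{-10})$ on all of $\Omega$. Dividing by its square root, we may assume that $\det X=1$. The map
\[
M(z,w)=X(z,w)^{-1}X(z,w-1)
\]
satisfies $M\circ S=DMD^{-1}$. As $D$ is unitary, $M=I+O(T^{-10})$ on all of $\Omega$.

\smallskip\noindent\textbf{Step 2: triangular factors.} For $k\in\Z$ and $\mu\in\R$, consider the function
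\[
\exp\big(2\pi i(k(z-ir)+\mu(w-iqr))\big)
\]
on $\Omega$. Its modulus is $e^{2\pi(k+\mu q)(r-y)}$, and $S$ multiplies it by $e^{2\pi i(k\alpha+\mu\eta)}$. If $\mu$ is chosen so that $k\alpha+\mu\eta=l+\vartheta$ with $l\in\Z$, then $k+\mu q=(ql-kp+q\vartheta)/\eta$. Here $ql-kp$ can be any integer. Taking $\vartheta=0$ and $\vartheta=2\theta$, we obtain functions $\zeta$ and $m$ of this form with
\[
\zeta\circ S=\zeta,\qquad m\circ S=e^{4\pi i\theta}m,\qquad |\zeta|=e^{-2\pi T(r-y)}\le|m|\le1 .
\]
The space $\Omega$ has $q$ components, which $S$ permutes cyclically. Each is a horizontal strip in the coordinate $w/q$. In this coordinate $S^q$ is the translation by $\eta$, and $\zeta$ is a constant multiple of $e^{-2\pi iTw/q}$. Thus $\zeta$ identifies $\Omega/S$ with the annulus $e^{-2\pi Tr}<|\zeta|<1$.

The function $g=\ln M_{11}=O(T^{-10})$ is $S$-invariant. Split its Laurent series in $\zeta$ into the positive, constant and negative parts, $g=g_++g_0+g_-$. By Cauchy's inequalities, $g_0$ is $O(T^{-10})$, and so is $g_-$ near the outer circle. Hence so is $g_+$. The Schwarz lemma and the symmetric argument at the inner circle give
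\[
g_+=O(T^{-10}|\zeta|),\qquad g_-=O(T^{-10}e^{-2\pi Ty}).
\]
Put $u=T^{-5}m$ and $v=(e^{g_+}-1)/u$. Both are $O(T^{-5})$. Multiplying out, we find
\[
M=U_-(M_{21}/M_{11})\,U_+(M_{11}M_{12})\,\Delta(g),
\]
and, as in Whitehead's lemma,
\[
\Delta(g_+)=U_-(-ve^{-g_+})\,U_+(u)\,U_-(v)\,U_+(-ue^{-g_+}).
\]
Therefore $M=e^{N_1}\cdots e^{N_7}\Delta(g_0)$, where $N_1,N_3,N_5$ are strictly lower triangular, $N_2,N_4,N_6$ are strictly upper triangular, and $N_7=\diag(g_-,-g_-)$. Each $N_j$ is holomorphic, is $O(T^{-5})$, and satisfies $N_j\circ S=DN_jD^{-1}$.

\smallskip\noindent\textbf{Step 3: a smooth conjugacy.} Apply Lemma \ref{glue} with
\[
\psi(z)=ae^{-2\pi iQ(z-ir)},\qquad\text{so that}\qquad \Re\psi=ae^{-2\pi Q(r-y)}\cos2\pi at .
\]
For $0\le t<1$ we have $wg_0=O(T^{-9})$, and so $\|Z\|\le Ce^a$. By \eqref{sign} and the bound on $g_-$, for $t\in I_j$ we have $\widetilde N_j=O(T^{-5})$, and $\widetilde N_j=O(e^{-ca})$ if moreover $y\ge r-1/Q$. Since $Q\le T^2$, it follows from \eqref{glued} that $\nu=Z^{-1}\bar\partial Z$ is $O(T^{-3})$ on $\mathcal U$ and, after decreasing $c$, that
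\begin{equation}\label{layer}
\nu=O(e^{-ca}),\qquad A^Z=D\Delta(\phi)+O(e^{-ca})\qquad\text{for } r-1/Q\le y<r .
\end{equation}
The function $\phi$ is entire. Since $\|Q\alpha\|_{\R/\Z}\le a/T$, it is $O(a^2/T)$ for $y\le r+1/Q$.

For $y\le r/2$ we have $|\psi|\le T^{-5}$, so $Z=I+O(T^{-5})$ and $\bar\partial Z=O(T^{-3})$. In this region we replace $Z$ by $\exp(\chi(y)\ln Z)$, where $\chi$ is a smooth cutoff equal to $0$ for $y\le r/4$ and to $1$ for $y\ge r/3$. The bound $\nu=O(T^{-3})$ is preserved, and now $Z=I$ near the real circle.

We return to the original basis, in which $D\Delta(\phi)$ becomes $R_{\theta+\phi/(2\pi i)}$. We extend $Z$ to a real smooth map on $\T_r$ by $Z(\bar z)=\overline{Z(z)}$. Then $\nu=Z^{-1}\bar\partial Z$ is real too.

\smallskip\noindent\textbf{Step 4: a holomorphic conjugacy.} For bounded $f$ on $\T_r$, the Cauchy transform
\[
\mathcal Kf(z)=\int_{\T_r}\cot\big(\pi(z-z')\big)f(z')\,dx'dy'
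\]
is continuous on $\C/\Z$ and bounded there by $C\|f\|_r$. It satisfies $\bar\partial\mathcal Kf=\mathbf 1_{\T_r}f$ in the sense of distributions, and it is real if $f$ is. By the contraction principle, the equation
\[
G=I-\mathcal K(\nu G)
\]
has a real continuous solution $G=I+O(T^{-3})$ on $\C/\Z$.

On $\T_r$ we have $\bar\partial G=-\nu G$, so $ZG$ is holomorphic. In particular $\det G$ is holomorphic on $\T_r$. It is also holomorphic for $|y|>r$, and it is continuous and bounded on $\C/\Z$. So it is a real constant close to $1$. Put $B=(\det G)^{-1/2}ZG$. Then $B\in C^\omega_r$, $\|B\|_r\le Ce^a$ and $A^B=(A^Z)^G$.

Let $G_0=I-\mathcal K(\mathbf 1_{\{|y|<r-1/Q\}}\nu G)$. This map is holomorphic for $y>r-1/Q$ and equals $I+O(T^{-3})$. By \eqref{layer} and symmetry, $G-G_0=O(e^{-ca})$. Therefore
\[
A^+(z)=G_0(z+\alpha)^{-1}R_{\theta+\phi(z)/(2\pi i)}G_0(z)
\]
is holomorphic and equal to $R_\theta+O(a^2/T)$ on the two-sided band $|y-r|<1/Q$, and
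\begin{equation}\label{near}
A^B=A^++O(e^{-ca})\qquad\text{for }r-1/Q<y<r .
\end{equation}
By symmetry and the maximum principle, $\|A^B-R_\theta\|_r\le Ca^2/T$.

\smallskip\noindent\textbf{Step 5: truncation.} Let $K=aQ=a^2q$ and $\Pi=\mathcal V_KA^B$. On each circle with $r-1/(2Q)<y<r$, the $k$-th Fourier coefficient of $A^+$ is $O(e^{-\pi|k|/Q})$. So $A^+-\mathcal V_KA^+=O(Qe^{-\pi a})$ there. By \eqref{near}, symmetry and the maximum principle,
\[
\|A^B-\Pi\|_r\le Ce^{-ca}.
\]
The trigonometric polynomials $\Pi-R_\theta$ and $\det\Pi-1$ are real and have degree at most $4K$. On $\T_r$ they are $O(a^2/T)$ and $O(e^{-ca})$ respectively. By \eqref{bern}, the same holds on $\T_{r+1/K}$. We take $\Gamma=(\det\Pi)^{-1/2}\Pi$ and decrease $c$ once more.
\end{proof}

\subsection{The real circle}
On the real circle no holomorphic correction is needed, but all matrices have to be real.

\begin{Proposition}\label{lower0}
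Let $A$ be as in Theorem \ref{main} with $h=0$, and fix $k\ge1$. Put
\[
\psi(x)=a\cos(2\pi a^2qx),\qquad \Gamma=\Delta(\psi-\psi(\cdot+\alpha)).
\]
For large $n$ there is $B\in C^\infty(\T,SL(2,\R))$ with $\|A^B-\Gamma\|_{C^k}\le e^{-a/2}$.
\end{Proposition}

\begin{proof}
Call a function, depending on $n$, \emph{moderate} if for each $l$ its $C^l$ norm is at most $T^{C_l}$. Apply Proposition \ref{apriori}(2) with the denominator $q_{n+1}$. After this conjugation, $A$ is moderate and $\|A-R_\theta\|_0\le C/T$.

We use Section \ref{sec:glue} with $\mathcal U=\T$, $b=aq$ and $\xi=a\eta$. Put
\[
X_0(x,w)=|\xi|\sum_{j\in\Z}e^{-\pi(w+j\xi)^2}A_j(x)^{-1}R_{j\theta}.
\]
As before, $X_0\circ S=AX_0R_{-\theta}$. The weights have sum $1+O(e^{-1/\xi^2})$. We have $\|A_j^{-1}R_{j\theta}-I\|\le e^{C|j\xi|/a}-1$ and, by Leibniz's rule, $\|A_j\|_{C^l}\le((1+|j|)T)^{C_l}e^{C|j\xi|/a}$. So on $\{|w|\le3\}$ the map $X_0$ is moderate and equals $I+O(1/a)$.

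Let $X=(\det X_0)^{-1/2}X_0R_{\theta w/\xi}$. Then $X$ is moderate on $\{|w|\le3\}$ and $X\circ S=AX$. The map $M=X(x,w)^{-1}X(x,w-1)$ is $S$-invariant and moderate, and
\[
M=R_{-\theta/\xi}+O(1/a).
\]
For any angle $\omega$, one of $\sin\omega$ and $\sin\omega+\cos\omega$ has modulus at least $1/3$. Hence there is a constant $\kappa\in\{0,1\}$ such that $M'=MU_-(\kappa)$ satisfies $|M'_{21}|\ge1/4$ everywhere. Then
\[
M=U_+\Big(\frac{M'_{11}-1}{M'_{21}}\Big)\,U_-(M'_{21})\,U_+\Big(\frac{M'_{22}-1}{M'_{21}}\Big)\,U_-(-\kappa)=:e^{N_2}e^{N_3}e^{N_4}e^{N_5}.
\]
These $N_j$ are real, $S$-invariant and moderate.

Apply Lemma \ref{glue} with $D=I$, $g_0=0$ and $N_1=N_6=N_7=0$. We have $\psi=a\cos2\pi aw$. By \eqref{sign}, on $I_j$ we have $|\psi|\ge a/2$ and $\widetilde N_j=e^{-2|\psi|}N_j$. So \eqref{glued} gives $\|A^Z-\Gamma\|_{C^k}\le T^{C_k}e^{-a}$, and $Z$ takes values in $SL(2,\R)$.
\end{proof}

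\section{A parabolic normal form}\label{sec:parabolic}

The next lemma is a discrete version of the reduction of a slow first order system to the equation $u''=Vu$. It is close in spirit to the reduction to Schr\"odinger form in \cite[Lemma 2.2]{AJ2}.

\begin{Lemma}\label{parabolic}
There are absolute constants $c_0,C>0$ with the following property. Let $0<\theta\le c_0$ and $A\in C^\omega_r$, with $\|A-R_\theta\|_r\le c_0\theta$. Then there is $B\in C^\omega_r$ such that
\[
\|B\|_r\le C\theta^{-1/2},\qquad \|A^B-P\|_r\le C\theta^2,\qquad\text{where } P=U_+(-1).
\]
\end{Lemma}

\begin{proof}
Put $\mathcal Su=A^{-1}u(\cdot+\alpha)$ for vector functions and $\mathcal Sf=f(\cdot+\alpha)$ for scalar functions, and let $\nabla=\mathcal S-1$. The operator $\mathcal S$ respects the products $fu$ and $\det(u,v)$, so $\nabla$ obeys the discrete Leibniz rule for them. All estimates below are on $\T_r$.

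Let $N=\lfloor1/(6\theta)\rfloor$ and
\[
u_0=\Big(\frac1N\sum_{j=0}^{N-1}\mathcal S^j\Big)^3e_1,\qquad f=\theta^{-1}\det(\nabla u_0,u_0),
\]
where $e_1$ is the first basis vector. For $0\le j\le3N$ we have $\mathcal S^je_1=R_{-j\theta}e_1+O(c_0)$. Since $\nabla\sum_{j<N}\mathcal S^j=\mathcal S^N-1$, we get $\nabla^ju_0=O(\theta^j)$ for $0\le j\le3$. For the same reason, $u_0$ and $\theta^{-1}\nabla u_0$ are within $O(c_0)$ of their values for $A=R_\theta$.

For $A=R_\theta$, the vector $u_0$ is constant and real, $|u_0|\ge1/8$, and $f=\theta^{-1}|u_0|^2\sin2\pi\theta$. Thus in general $\Re f\ge1/20$, if $c_0$ is small. By Leibniz's rule, $\nabla^jf=O(\theta^j)$ for $0\le j\le2$. By Taylor's formula the same bounds hold for $\ln f$ and $f^{-1/2}$, and hence for $u=f^{-1/2}u_0$.

Let $B_0$ be the matrix with columns $\nabla u$ and $u$. Its determinant is
\[
d=\det(\mathcal Su,u)=(f\,\mathcal Sf)^{-1/2}\theta f=\theta e^{-\frac12\nabla\ln f}.
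\]
Hence $\mathcal Sd/d=e^{-\frac12\nabla^2\ln f}=1+O(\theta^2)$. The columns of $A^{-1}B_0(\cdot+\alpha)$ are $\nabla u+\nabla^2u$ and $\nabla u+u$. By Cramer's rule, and by taking determinants,
\[
(A^{B_0})^{-1}=\begin{pmatrix}x_1&1\\x_2&1\end{pmatrix},\qquad
x_2=\frac{\det(\nabla u,\nabla^2u)}{d}=O(\theta^2),\qquad x_1-x_2=\frac{\mathcal Sd}{d}.
\]
So $A^{B_0}=P+O(\theta^2)$. Finally, $B=d^{-1/2}B_0$ belongs to $C^\omega_r$ and $A^B=(\mathcal Sd/d)^{1/2}A^{B_0}$.
\end{proof}

\section{Almost reducibility}\label{sec:ar}

We now prove Theorem \ref{main}(1). Write $\tau=\tau(\alpha)$. We may assume that $0<s<2\tau$.

Let $\mathcal O$ be the closure of $\{A^B:B\in\mathcal G_h\}$ for the norm $\|\cdot\|_{h,s}$. It is invariant under conjugation by $\mathcal G_h$. The conjugates of $P$ by constant diagonal matrices accumulate at $I$, and so do the conjugates $R_{\theta-k\alpha}$ of $R_\theta$ by $z\mapsto R_{kz}$. So it suffices to show that $\mathcal O$ contains $P$ or a rotation.

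In Sections \ref{ss:crit} and \ref{ss:dioph} we fix a finite $\tau'\in(s/2,\tau)$, and then $\sigma\le1/10$ with $(8+4s)\sigma+s/\tau'<2$. We let $n\to\infty$ along a sequence of scales with $T\ge q^{\tau'}$. Then
\begin{equation}\label{small}
a^{8+4s}q^sT^{-2}\to0 .
\end{equation}

\subsection{The case $h=0$}\label{ss:crit}
Take $B$ and $\Gamma$ from Proposition \ref{lower0}, with $k>s$. Let $\delta=1/(a^4q)$ and $\theta=a^4/T$. Then $\|\Gamma-I\|_\delta\le Ca^3/T$.

Let $B'(z)=R_{lz}$ with $l=\pm a^4q$, the sign being chosen so that $-l\alpha\equiv\theta\pmod1$. Since $\|B'\|_\delta\le C$, we have
\[
\|\Gamma^{B'}-R_\theta\|_\delta\le Ca^3/T\le c_0\theta .
\]
Lemma \ref{parabolic} gives $B''$ with $\|\Gamma^{B'B''}-P\|_\delta\le C\theta^2$. By \eqref{cauchy}, $\|B'B''\|_{C^k}\le T^C$ and
\[
\|A^{BB'B''}-P\|_{0,s}\le C\delta^{-s}\theta^2+T^Ce^{-a/2}.
\]
This tends to zero by \eqref{small}. Since $\mathcal G_0$ is dense in $C^\infty(\T,SL(2,\R))$, we conclude that $P\in\mathcal O$.

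\subsection{The case $h>0$ and $\tau<\infty$}\label{ss:dioph}
Lemma \ref{parabolic} requires a small angle, and on a strip of fixed width it costs a factor $e^{CT}$ to adjust the angle. We pay this at the start, and then apply Proposition \ref{lower} twice.

Let $n'$ be the least index with $T_{n'}\ge T^{2/\sigma}$, and let $q',T',a'$ be the parameters of scale $n'$. Then $q'\le T_{n'-1}<T^{2/\sigma}$. Since $\tau<\infty$, we have
\[
T'\le T^C,\qquad a'\ge T^2-1,\qquad (a')^2/T'\le T^{-16}.
\]
Put
\[
\delta_2=e^{-T^{3/2}},\qquad \delta_1=\frac1{(a')^2q'},\qquad \delta_0=\frac1{a^2q}.
\]
For large $n$ we have $\delta_2<T^{-C}\le\delta_1\le\delta_0$.

Proposition \ref{apriori}(1) conjugates $A$ to within $C\delta_2\ln(1/\delta_2)$ of a rotation $R_{\theta'}$ on $\T_{h+\delta_2}$. Choose $0\le k<q_{n+1}$ and $\theta\equiv\theta'-k\alpha\pmod1$ with $|\theta-a^3/T|\le4/T$. A further conjugation by $R_{kz}$ multiplies the error by at most $e^{CT}$. We obtain $B_3\in C^\omega_{h+\delta_2}$ with
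\[
\|A^{B_3}-R_\theta\|_{h+\delta_2}\le e^{-T}\le(T')^{-12}.
\]
Proposition \ref{lower} at scale $n'$, with $r=h+\delta_2$, gives $B_2$ and $\Gamma_1$ with
\[
\|A^{B_3B_2}-\Gamma_1\|_{h+\delta_2}\le e^{-ca'},\qquad \|\Gamma_1-R_\theta\|_{h+\delta_1}\le T^{-12}.
\]
Proposition \ref{lower} at scale $n$, applied to $\Gamma_1$ with $r=h+\delta_1$, gives $B_1$ and $\Gamma_0$ with
\[
\|B_1\|_{h+\delta_1}\le Ce^a,\qquad \|\Gamma_1^{B_1}-\Gamma_0\|_{h+\delta_1}\le e^{-ca},\qquad
\|\Gamma_0-R_\theta\|_{h+\delta_0}\le Ca^2/T\le c_0\theta .
\]
Finally, Lemma \ref{parabolic} gives $B_0$ with
\[
\|B_0\|_{h+\delta_0}\le CT^{1/2},\qquad \|\Gamma_0^{B_0}-P\|_{h+\delta_0}\le Ca^6T^{-2}.
\]
Let $B=B_3B_2B_1B_0\in\mathcal G_h$. Applying \eqref{cauchy} to each of the three errors on its own strip, we get
\[
\|A^B-P\|_{h,s}\le C\big(\delta_0^{-s}a^6T^{-2}+\delta_1^{-s}Te^{-ca}+\delta_2^{-s}Te^{2a-ca'}\big).
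\]
The first term tends to zero by \eqref{small}, the second because $\delta_1\ge T^{-C}$, and the third because $a'\ge T^2-1$. Hence $P\in\mathcal O$.

\subsection{The case $h>0$ and $\tau=\infty$}
Fix $\sigma\le1/10$ with $(2+2s)\sigma\le1/2$, and let $n\to\infty$ along scales with $q^s\le T^{1/4}$. Apply Proposition \ref{apriori}(1) with $\delta=T^{-13}$, and then Proposition \ref{lower} with $r=h+\delta$. By \eqref{cauchy}, we obtain $B\in\mathcal G_h$ and $\theta\in[0,1)$ with
\[
\|A^B-R_\theta\|_{h,s}\le C(a^2q)^sa^2T^{-1}+CT^{13s}e^{-ca}\to0 .
\]
The angles converge along a subsequence, so $\mathcal O$ contains a rotation. This completes the proof of Theorem \ref{main}(1). \qed

\section{Sharpness of the exponent}\label{sec:sharp}

\subsection{A local statement}
Almost reducibility near constants in sufficiently high finite regularity is known from \cite{Ch,CCYZ}. We need it for every $s>2\tau(\alpha)$. The proof combines Eliasson's removal of resonances \cite{E} with analytic smoothing and R\"ussmann's summation of small divisors \cite{R}. To reach the exponent $2\tau(\alpha)$, we keep the constant part diagonal and allow the condition number of the conjugacy to be about the inverse of the error.

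\begin{Proposition}\label{kam}
Let $s>2\tau(\alpha)$ and let $D_0\in GL(2,\C)$ be diagonal. There is $\epsilon>0$ such that every analytic $A:\T\to GL(2,\C)$ with $\|A-D_0\|_{C^s}<\epsilon$ satisfies
\[
\liminf_{y\to0^+}\frac{|L_y(A)-L_0(A)|}{y}=0 .
\]
\end{Proposition}

\begin{proof}
Choose $\tau(\alpha)<\tau_1<\tau_2<s/2$, and then $\sigma>0$ so small that
\begin{equation}\label{exps}
\tau_2(1-2\sigma)>\tau_1(1+\sigma),\qquad s>\tau_2(1+\sigma)(2+\sigma).
\end{equation}
Let $\delta_0$ be small, $\delta_{j+1}=\delta_j^{1+\sigma}$ and $\e_j=\delta_j^{\tau_2}$. The constants below do not depend on $j$ or $\delta_0$. Put $A^{(j)}=\mathcal V_{\lceil1/\delta_j\rceil}A$. For $\epsilon\le1$,\begin{equation}\label{smooth}
\|A^{(j+1)}-A^{(j)}\|_{\delta_{j+1}}\le C\delta_j^s
\end{equation}
by Jackson's theorem and \eqref{bern}. We construct holomorphic maps $B_j:\T_{\delta_j}\to GL(2,\C)$ and diagonal matrices $D_j$, with $\|D_j^{\pm1}\|\le2\|D_0^{\pm1}\|$, such that
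\begin{equation}\label{induct}
\|(A^{(j)})^{B_j}-D_j\|_{\delta_j}\le\e_j,\qquad \|B_j\|_{\delta_j}\|B_j^{-1}\|_{\delta_j}\le\e_j^{-1-\sigma}.
\end{equation}
For $j=0$ we take $B_0=I$, which works if $\epsilon$ is small compared with $\e_0$.

Assume \eqref{induct}, and write $D=D_j=\diag(\lambda_1,\lambda_2)$, $F=(A^{(j)})^{B_j}-D$ and $K=1/\delta_{j+1}$. The estimates in the inductive step are on $\T_{\delta_{j+1}}$, where the exponentials $e^{2\pi ikz}$ with $|k|\le K$ are bounded by $e^{2\pi}$.

\smallskip\noindent\emph{Nonresonant modes.} The divisor attached to the mode $k$ of the entry $(l,m)$ is $\lambda_me^{2\pi ik\alpha}-\lambda_l$. The points $\lambda_me^{2\pi ik\alpha}$ with $|k|\le K$ lie on a circle and are $2\varrho$-separated, with $\varrho=cK^{-\tau_1}$. So in each entry at most one of these divisors has modulus less than $\varrho$; we call its mode resonant. The inverse squares of the moduli of the others have sum at most $C\varrho^{-2}$. In the diagonal entries the resonant mode is $k=0$. The entry $(1,2)$ has a resonant mode $k_0$ exactly when the entry $(2,1)$ has the resonant mode $-k_0$. If there is none, we put $k_0=0$.

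Write $F=F_{\rm res}+F_{\rm nr}+F_{>K}$ accordingly, where the last term collects the modes $|k|>K$. Then $F_{\rm res}=O(\e_j)$, and $F_{>K}=O(\e_j^2)$ because $K\delta_j=\delta_j^{-\sigma}$. Solve $Y(\cdot+\alpha)D-DY=F_{\rm nr}$ mode by mode. By Cauchy--Schwarz and Parseval, $Y=O(K^{\tau_1}\e_j)$, which is small. Since
\[
(D+F)(I+Y)=(I+Y(\cdot+\alpha))(D+F_{\rm res})+FY-Y(\cdot+\alpha)F_{\rm res}+F_{>K},
\]
we have $(D+F)^{I+Y}=D+F_{\rm res}+O(K^{\tau_1}\e_j^2)$.

\smallskip\noindent\emph{Resonant modes.} The map $J(z)=\diag(e^{2\pi ik_0z},1)$ and its inverse are bounded by $C$. It conjugates $D+F_{\rm res}$ to a constant matrix $M=D'+O(\e_j)$, where $D'=\diag(\lambda_1e^{-2\pi ik_0\alpha},\lambda_2)$.

Let $v$ be a unit eigenvector of $M$ with eigenvalue $\lambda$. Since $D'$ is normal,
\[
|(M-\lambda)^*v|\le|(D'-\lambda)v|+C\e_j\le C\e_j .
\]
So if $U$ is unitary with first column $v$, then $U^{-1}MU$ is upper triangular, and its off-diagonal entry is $O(\e_j)$. Let $D_{j+1}$ be its diagonal part. Each eigenvalue of $M$ is within $C\e_j$ of an entry of $D'$. As $\sum_j\e_j$ is small, the bounds on $D_{j+1}^{\pm1}$ persist.

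Conjugation by $\diag(\kappa,1)$, with $\kappa=C_1\e_j^{-\sigma}$ and $C_1$ a large constant, makes the off-diagonal entry smaller than $\e_{j+1}/3$. Put $B_{j+1}=B_j(I+Y)JU\diag(\kappa,1)$. Then
\[
\|B_{j+1}\|_{\delta_{j+1}}\|B_{j+1}^{-1}\|_{\delta_{j+1}}\le C\e_j^{-1-2\sigma}\le\e_{j+1}^{-1-\sigma},
\]
and, by \eqref{smooth} and \eqref{exps},
\[
\|(A^{(j+1)})^{B_{j+1}}-D_{j+1}\|_{\delta_{j+1}}\le\tfrac13\e_{j+1}+CK^{\tau_1}\e_j^{2-\sigma}+C\delta_j^s\e_{j+1}^{-1-\sigma}\le\e_{j+1}.
\]
This completes the induction.

\smallskip\noindent\emph{Conclusion.} Since $A$ is analytic, $\|A-A^{(j)}\|_{\delta_j}$ is exponentially small in $1/\delta_j$ for large $j$. Hence $\|A^{B_j}-D_j\|_{\delta_j}\le2\e_j$ for large $j$. We claim that
\[
L_y(A)=\ln\|D_j\|+O(\e_j)\qquad\text{for }|y|<\delta_j .
\]
The upper bound is clear. For the lower bound, say $|\lambda_1|\ge|\lambda_2|$. If $|\lambda_1|-|\lambda_2|\ge8\e_j$, the cone $\{|v_2|\le|v_1|\}$ is invariant, and in it $|v_1|$ is multiplied by at least $|\lambda_1|-4\e_j$ at each step. Otherwise the length of every vector is multiplied by at least $|\lambda_1|-10\e_j$. This proves the claim. Taking $y=\delta_j/2$ and using $\tau_2>1$, we obtain the proposition.
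\end{proof}

\subsection{Proof of Theorem \ref{main}(2) and Corollary \ref{cor}}
Suppose that conjugates of $A(\cdot+ih)$ converge in $C^s$ to an invertible constant. Constant conjugacies bring this limit arbitrarily close to the diagonal matrix $D_0$ of its eigenvalues. Fix $2\tau(\alpha)<s'<s$. A $C^s$ conjugacy can be approximated in $C^{s'}$ by trigonometric polynomials. So $A(\cdot+ih)$ has analytic conjugates arbitrarily close to $D_0$ in $C^{s'}$.

An analytic conjugacy preserves $L_y$ for small $y$. By Proposition \ref{kam}, the right derivative of $y\mapsto L_y(A)$ at $h$ vanishes. This function is piecewise affine, so it vanishes on an interval to the right of $h$. This contradicts the hypothesis.

Corollary \ref{cor} follows by taking $h=h(E)$, since Schr\"odinger cocycles are homotopic to a constant. When $\tau(\alpha)=\infty$, a diagonal choice in $s$ gives a single sequence of conjugates that converges with all derivatives. \qed

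\end{document}
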